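\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\CD}{\mathcal D}
\newcommand{\GV}{\mathfrak V}
\newcommand{\GW}{\mathfrak W}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Cb}{C_b^\infty}
\newcommand{\negl}{O(\rho^{-\infty})}
\DeclareMathOperator{\op}{Op}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Complete spectral asymptotics]{Complete spectral asymptotics for quasi-periodic
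Schr\"odinger operators with arbitrary frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Spectral function, integrated density of states, quasi-periodic operators,
gauge transformation}
\subjclass[2020]{Primary 35P20, 35J10; Secondary 47A55, 81Q10}

\begin{abstract}
We study the Schr\"odinger operator in $\R^d$, $d\ge2$, with smooth quasi-periodic
electric and magnetic potentials. Its spectral function is shown to have a complete
high-energy expansion in each of the following cases: (i) $d=2$; (ii) the potentials
are finite trigonometric sums; (iii) the frequencies are non-Liouville, for instance
algebraic. In the first two cases nothing is assumed about the frequencies. The
expansion persists when a smooth impurity of size $O(|x|^{-1})$ is added. This proves
the Parnovski--Shterenberg conjecture for these classes, which contain the
trigonometric quasicrystal potentials and all locally perturbed smooth periodic
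potentials.
\end{abstract}

\maketitle

\section{Introduction}

The spectral function $e(\la;x,y)$ of the operator $-\Delta+V$ is the integral kernel of
its spectral projection for $(-\infty,\la]$. On a compact manifold it is a step
function of $\la$, and the jumps rule out a complete expansion in powers of $\la$. In
$\R^d$ a fast particle can escape, and such an expansion becomes possible. Parnovski
and Shterenberg \cite{PSh3} conjectured that it exists whenever $V$ is bounded together
with all its derivatives; see also \cite{GPS}. For almost periodic $V$ the mean value
of $e(\la;x,x)$ is the integrated density of states \cite{Shu}, so the question includes
the older problem of the high-energy behaviour of that quantity.

The known results come from two different methods. For compactly supported potentials
the expansion was obtained by Popov and Shubin \cite{PoS} and Vainberg \cite{Vai} from
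the wave equation. Periodic and almost periodic potentials are treated by perturbation
theory. After partial expansions in \cite{HM}, \cite{Kar}, \cite{Sob}, the complete
expansion of the density of states was found in \cite{PSh1} for periodic potentials in
the plane, and in \cite{PSh2} for periodic and generic almost periodic potentials in
all dimensions. Magnetic and other unbounded perturbations were included in \cite{MPS},
the spectral function itself was treated in \cite{PSh3}, and a semiclassical version is
due to Ivrii \cite{Ivr}. For $d=1$ Galkowski \cite{Gal} allowed decaying perturbations
of almost periodic potentials, and the full one-dimensional conjecture was then proved
in \cite{GPS}.

For $d\ge2$ these results do not cover all finite sums
$V=\sum V_\theta e^{i\theta\cdot x}$. They rely on Condition~A of \cite{PSh2}: any $d$
vectors of the group generated by the frequencies must generate a discrete subgroup.
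This is true generically, but false for the standard quasicrystal potentials. For example, if
\begin{equation}\label{penta:eq}
V(x)=\sum_{j=0}^4\cos(\theta_j\cdot x),\qquad
\theta_j=\Bigl(\cos\frac{2\pi j}5,\ \sin\frac{2\pi j}5\Bigr),
\end{equation}
then $\theta_1+\theta_4$ is an irrational multiple of $\theta_0$. For infinite Fourier
series one needs, in addition, Diophantine bounds on the lengths of the frequencies and
on the angles between them. Finally, as far as we know, the conjecture has remained
open for $d\ge2$ even when $V$ is the sum of a periodic and a compactly supported
function.

In this paper we remove Condition~A in every dimension, we remove all arithmetic
conditions in the plane, and we allow impurities of size $O(|x|^{-1})$; see Theorems
\ref{main:thm} and \ref{qp:thm}. Magnetic potentials are included.

The proof isolates one dynamical property, which we call stability: a momentum of
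large size $\rho$ changes by $o(\rho)$ during any time polynomial in $\rho$. Stability
forbids the particle to return to its starting point, and this gives the expansion
by a Tauberian argument. The use of propagation over polynomially long times for this
purpose is taken from \cite{Ivr} and \cite{GPS}. Stability itself is a quantum analogue of
Nekhoroshev's theorem \cite{Nek}; related estimates on tori underlie \cite{Bou} and \cite{BLM}.

We establish stability by the method which Parnovski and Sobolev \cite{PS} developed
for the Bethe--Sommerfeld conjecture. A gauge transformation eliminates the non-resonant
transitions $\xi\to\xi+\theta$, and the remaining transitions divide the momentum space
into classes of resonant congruent points. Condition~A makes these classes finite, so
that the operator splits into finite matrices. Without it the classes may be infinite.
However, the argument of \cite{PS} still bounds their \emph{diameter}, and nothing else
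is needed for stability. If the frequencies can be abnormally short or abnormally close
to parallel, then both steps of this method break down. In the plane we overcome this
by working only near two non-resonant directions. There we build approximate
eigenfunctions whose construction involves the frequencies only through the ratios
$\theta/(\xi\cdot\theta)$ and polynomial factors. They form barriers which the momentum
cannot cross, much as invariant tori do in classical systems with two degrees of freedom.

The paper is arranged as follows. Section~\ref{main:sect} contains the assumptions and
the main results. In Section~\ref{stab:sect} we define stability and show that
impurities preserve it. The gauge transformation is constructed in
Section~\ref{gauge:sect}, and the resonant classes are estimated in
Section~\ref{geom:sect}. Section~\ref{plane:sect} deals with arbitrary frequencies in the
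plane. The expansion is derived from stability in Section~\ref{proof:sect}.

\section{Almost periodic operators. Main result}\label{main:sect}

\subsection{Classes of potentials}
Let $\Cb$ be the space of functions on $\R^d$, $d\ge2$, which are bounded with all
derivatives. For real $a=(a_1,\dots,a_d)$ and $V$ in $\Cb$ the operator
\begin{equation}\label{h:eq}
H=H(a,V)=(D-a)^2+V,\qquad D=-i\nabla,
\end{equation}
is self-adjoint on the Sobolev space $\mathsf H^2(\R^d)$. For a set $\Theta\subset\R^d$
we write $\Theta_K=\Theta+\dots+\Theta$ ($K$ summands). We use two conditions on the
pair $(a,V)$.

\medskip\noindent\textbf{Condition I.} For any $M,K\in\mathbb N$, any $\delta>0$ and all
sufficiently large $\rho$, there are a finite set $\Theta=-\Theta\ni0$ and real
trigonometric polynomials $\tilde a$, $\tilde V$ with frequencies in $\Theta$, such
that, with $r=\rho^\delta$,
\begin{equation}\label{I:eq}
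\|a-\tilde a\|_{C^1}+\|V-\tilde V\|_{L^\infty}\le\rho^{-M},\qquad
\card\Theta_K\le r,\qquad \max_{\theta\in\Theta_K}|\theta|\le r.
\end{equation}

\noindent\textbf{Condition II.} Condition I holds, and $\Theta$ can be chosen so that also
\begin{equation}\label{II:eq}
|\theta_1\wedge\dots\wedge\theta_m|\ge r^{-1}
\end{equation}
for all linearly independent $\theta_1,\dots,\theta_m\in\Theta_K$, $1\le m\le d$.
\medskip

Condition I has no arithmetic content. Condition II places no restriction on linearly
dependent vectors, which are the subject of Condition~A.

The pair $(a,V)$ is called \emph{smooth quasi-periodic}, with a real $d\times l$ frequency
matrix $\Omega$, if
\begin{equation}\label{qp:eq}
(a,V)(x)=\sum_{n\in\Z^l}c_ne^{i(\Omega n)\cdot x},\qquad c_{-n}=\overline{c_n},\qquad
|c_n|=O(|n|^{-\infty}).
\end{equation}
We call $\Omega$ \emph{non-Liouville} if there is a number $C$ such that for all $R\ge2$
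and all $n_1,\dots,n_m\in\Z^l$ with $|n_j|\le R$, the quantity
$|\Omega n_1\wedge\dots\wedge\Omega n_m|$ is either zero or at least $R^{-C}$.

\subsection{The spectral function}
Let
\[
e_0(\la;z)=(2\pi)^{-d}\int_{|\xi|^2\le\la}e^{i\xi\cdot z}d\xi
\]
be the spectral function of $H_0=-\Delta$. For bounded $z$ and $\la\ge1$ one has
$\partial_\la^je_0=O(\la^{(d-j)/2})$. The Hadamard (heat kernel) coefficients of an
operator $H$ of the form \eqref{h:eq} are defined by
\begin{equation}\label{had:eq}
\begin{split}
u_0(x,y)&=\exp\Bigl(i\int_0^1a(y+s(x-y))\cdot(x-y)\,ds\Bigr),\\
u_j(x,y)&=-u_0(x,y)\int_0^1s^{j-1}\bigl(u_0^{-1}Hu_{j-1}\bigr)(y+s(x-y),y)\,ds,
\end{split}
\end{equation}
where $H$ acts in the first variable. These functions are smooth, and each of their
derivatives is bounded by a polynomial in $|x-y|$.

Our main result is as follows.

\begin{thm}\label{main:thm}
Let $a,V,W\in\Cb$ be real, and let $W(x)=O(|x|^{-1})$ as $|x|\to\infty$. Suppose that
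either $d=2$ and $(a,V)$ satisfies Condition~I, or $d\ge2$ and $(a,V)$ satisfies
Condition~II. Let $e$ and $u_j$ be the spectral function and the Hadamard coefficients
of $H(a,V+W)$. Then for any $J\in\mathbb N$ and $L>0$
\begin{equation}\label{main:eq}
e(\la;x,y)=\sum_{j=0}^{J-1}u_j(x,y)\,\partial_\la^je_0(\la;x-y)+O\bigl(\la^{(d-J)/2}\bigr),
\qquad\la\to\infty,
\end{equation}
uniformly in $x,y\in\R^d$ with $|x-y|\le L$.
\end{thm}

For quasi-periodic potentials this takes the following form.

\begin{thm}\label{qp:thm}
Let $(a,V)$ be smooth quasi-periodic, and let $W$ be as above. Then \eqref{main:eq} holds
in each of the following cases:
\begin{enumerate}
\item[(i)] $d=2$, and $\Omega$ is arbitrary;
\item[(ii)] $d\ge2$, the sum \eqref{qp:eq} is finite, and $\Omega$ is arbitrary;
\item[(iii)] $d\ge2$, and $\Omega$ is non-Liouville.
\end{enumerate}
\end{thm}

Theorem \ref{qp:thm} follows at once from Theorem \ref{main:thm}. Truncate \eqref{qp:eq} at
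$|n|\le\rho^\varkappa$ with a small $\varkappa>0$. This gives \eqref{I:eq} for every
$\Omega$, and \eqref{II:eq} for non-Liouville $\Omega$. In case (ii) one takes $\Theta$
independent of $\rho$; then \eqref{II:eq} concerns finitely many positive numbers and
holds for large $\rho$.

\begin{rem}
The square of $|\Omega n_1\wedge\dots\wedge\Omega n_m|$ is a polynomial in the entries of
$\Omega$, of degree at most $2d$, with integer coefficients of size $O(R^{2d})$. Hence
all matrices with algebraic entries are non-Liouville, by Liouville's inequality, and so
are almost all matrices, by the Borel--Cantelli lemma. The property is preserved by
invertible linear maps of $\R^d$. In particular, (iii) includes all smooth periodic
potentials.
\end{rem}

\begin{rem}
On the diagonal \eqref{main:eq} is an expansion in the powers $\la^{d/2-j}$. For $W=0$,
taking the mean value in $x$ gives the complete expansion of the integrated density of
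states. For even $d$ the series terminates. Thus for every smooth quasi-periodic pair
$(a,V)$ in the plane, for example for \eqref{penta:eq},
\[
e(\la;x,x)=\frac{\la-V(x)-W(x)}{4\pi}+O(\la^{-\infty}).
\]
The one smooth quasi-periodic case which we do not settle is that of an infinite series
\eqref{qp:eq} with a Liouville matrix $\Omega$ in dimension $d\ge3$.
\end{rem}

\subsection{Notation}
Throughout, $\rho=\sqrt\la$ is large, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $B(\xi,R)$ is
an open ball. For a measurable set $X\subset\R^d$ we denote by $\CP(X)$ the Fourier
multiplier by the indicator of $X$. We write $f\ll g$ if $f\le Cg$. Constants may depend
on the potentials and on parameters fixed before $\rho$, such as $\ep,N,J,L$, but never
on $\rho$, on the time $t$, or on points, directions and subsets of $\R^d$. A number,
function or operator is \emph{negligible} if its norm is $\negl$. Norms without subscript
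refer to $L^2(\R^d)$. We fix an even function $\iota\in C_0^\infty(-1,1)$ such that
$0\le\iota\le1$ and $\iota=1$ on $[-1/2,1/2]$.

\section{Stability of the momentum}\label{stab:sect}

In this section $H$ is any operator \eqref{h:eq} with real $a,V\in\Cb$.

\subsection{Definition and auxiliary estimates}

\begin{defn}
The operator $H$ is \emph{stable} if for all $\ep\in(0,1)$ and $N\in\mathbb N$
\begin{equation}\label{stab:eq}
\|\CP(Y)e^{-itH}\CP(X)\|\ll\rho^{-N},\qquad|t|\le\rho^N,
\end{equation}
whenever $X\subset\{\ep\rho\le|\xi|\le\ep^{-1}\rho\}$ and $\dist(X,Y)\ge\ep\rho$.
\end{defn}

Since $N$ is arbitrary, the operator in \eqref{stab:eq} is then negligible on every time
interval of polynomial length. The set $X$ can be covered by a bounded number of balls
with radii a small multiple of $\rho$. Therefore, to prove stability it suffices to
verify \eqref{stab:eq}, for all $N$ and all $\ep<1/100$, in the case
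\begin{equation}\label{balls:eq}
X=B(\xi_0,\ep\rho),\qquad Y=\R^d\setminus B(\xi_0,10\ep\rho),\qquad|\xi_0|=\rho.
\end{equation}

For $f\in C_0^\infty(\R)$ the operator $f(H/\la)$ is a semiclassical pseudo-differential
operator with parameter $\rho^{-1}$. Its symbol decays rapidly in $\xi$, uniformly in $x$, and
all terms of its expansion are linear combinations of the functions $f^{(k)}(|\xi|^2)$, with
leading term $f(|\xi|^2)$ and $k\ge1$ in the others; see \cite[Chapter 8]{DS}. We record the
standard consequences.

\begin{prop}\label{calc:prop}
Let $f\in C_0^\infty(\R)$ and $\chi\in C_0^\infty(\R^d)$.
\begin{enumerate}
\item[(i)] The kernel of $f(H/\la)$ is $O(\rho^d\langle\rho(x-y)\rangle^{-k})$ for every $k$.
\item[(ii)] If $\chi=1$ near $\{\xi:|\xi|^2\in\supp f\}$, then $f(H/\la)(1-\chi(D/\rho))$
is negligible as an operator between any two Sobolev spaces.
\item[(iii)] If $f=1$ near $\{|\xi|^2:\xi\in\supp\chi\}$, then $(1-f(H/\la))\chi(D/\rho)$ is
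negligible.
\end{enumerate}
\end{prop}

As $f(H/\la)$ commutes with $e^{-itH}$, parts (ii) and (iii) show that for fixed $\ep<1/100$
\begin{equation}\label{energy:eq}
\bigl\|\CP\bigl(\{||\xi|-\rho|\ge2\ep\rho\}\bigr)e^{-itH}
\CP\bigl(\{||\xi|-\rho|\le\ep\rho\}\bigr)\bigr\|=\negl
\end{equation}
uniformly in $t\in\R$. So only the direction of the momentum is in question.

Let $\om$ be a unit vector and $\Pi=\om\cdot(D-a)$. If $g'=-w^2$, where $g$ and $w$ are real
functions evaluated at $x\cdot\om+\mathrm{const}$, then
\begin{equation}\label{comm:eq}
i[H,g]=-2w\Pi w.
\end{equation}

\begin{lem}\label{flux:lem}
Let $w$ be real and vary in a bounded subset of $\Cb$.
\begin{enumerate}
\item[(i)] If $\dist(X,Y)\ge\ep\rho$, then $\CP(Y)w\CP(X)$ is negligible.
\item[(ii)] If $\|v\|_{\mathsf H^2}\ll\rho^C$ and $\CP(\{\xi\cdot\om<\rho/2\})v$ is negligible, then
\[
2(\Pi wv,wv)\ge\frac\rho2\|wv\|^2-\negl.
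\]
\end{enumerate}
\end{lem}

\begin{proof}
The function $w_1=\iota(|D|/(\ep\rho))w$ has spectrum in $B(0,\ep\rho)$, and
$\|w-w_1\|_{C^1}=\negl$. This proves (i). In (ii) the function
$\CP(\{\xi\cdot\om<\rho/2\})v$ is negligible in $\mathsf H^1$ by interpolation. Taking
$\ep=1/6$, we see that $wv$ differs negligibly in $\mathsf H^1$ from a function with
spectrum in $\{\xi\cdot\om\ge\rho/3\}$. On such functions the form of $\Pi$ is at least
$\rho/4$.
\end{proof}

\subsection{Impurities}

\begin{prop}\label{imp:prop}
Let $W\in\Cb$ be real and $|W(x)|\ll\langle x\rangle^{-1}$. If $H$ is stable, then so is $H+W$.
\end{prop}

\begin{proof}
Fix $N$. Let $X,Y$ be as in \eqref{balls:eq}, $\om=\xi_0/\rho$, and $v=\CP(X)v$, $\|v\|=1$. Put
\[
R=\rho^{2N},\qquad W_1=W\langle x/R\rangle^{-2},\qquad
w(s)=\langle s\rangle^{-1/2}\langle s/R\rangle^{-1},\qquad g(s)=\int_s^\infty w^2,
\]
and evaluate $w,g$ at $s=x\cdot\om$. Then $|W_1|\ll w^2$ and $0\le g\ll\log\rho$. Since
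$|W-W_1|\ll R^{-1}$, we may replace $W$ by $W_1$ in \eqref{stab:eq}. For $0\le t\le\rho^N$
consider the terms of the Dyson series,
\[
v_0(t)=e^{-itH}v,\qquad v_j(t)=-i\int_0^te^{-i(t-s)H}W_1v_{j-1}(s)\,ds.
\]
Each of them is polynomially bounded in $\mathsf H^2$. By induction on $j$, using the stability
of $H$ and Lemma \ref{flux:lem}(i), the function $\CP(\R^d\setminus B(\xi_0,\ep'\rho))v_j(t)$
is negligible for every fixed $\ep'>\ep$. In particular Lemma \ref{flux:lem}(ii) applies to
$v_j(t)$.

Let $I_j=\int_0^{\rho^N}\|wv_j(t)\|^2dt$. We integrate the derivative of the non-negative function
$(gv_j,v_j)$ and use \eqref{comm:eq}. This gives $\rho I_0\ll\log\rho$, and, since
$v_j(0)=0$ for $j\ge1$,
\[
\rho I_j\ll(I_{j-1}I_j)^{1/2}\log\rho+\negl.
\]
Hence $I_j\ll\rho^{-j}$. By Duhamel's formula,
\[
\Bigl\|e^{-it(H+W_1)}v-\sum_{j=0}^nv_j(t)\Bigr\|\le\int_0^{\rho^N}\|W_1v_n\|\,dt
\ll\rho^{(N-n)/2}.
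\]
Take $n=3N$ and recall that each $\CP(Y)v_j(t)$ is negligible. For negative times the proof
is the same, with $g(s)=\int_{-\infty}^sw^2$.
\end{proof}

\section{The gauge transformation}\label{gauge:sect}

In this section and the next we assume Condition II. The construction is a step-by-step
version of that in \cite[\S4]{PS}. We fix $J,M\in\mathbb N$ and set
\[
\delta=\frac1{100d^2},\qquad r=\rho^\delta,\qquad\Lambda=\rho^{3/4}.
\]
The number of commutators taken below depends only on $J$. Hence all frequencies which
occur belong to $\Theta_K$ for some $K=K(J)\ge2$ known in advance. We choose
$\Theta,\tilde a,\tilde V$ satisfying \eqref{I:eq} and \eqref{II:eq} for these $M,K,\delta$.
The Fourier coefficients of $\tilde a$, $\tilde V$ and $|\tilde a|^2$ are mean values of
uniformly bounded functions, and so they are $O(1)$.

\subsection{Symbols}
A \emph{symbol} is a family $b=(b_\theta)_{\theta\in\Theta_K}$ of functions in $C_0^\infty(\R^d)$.
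Define
\begin{equation}\label{norm:eq}
\op(b)=\sum_\theta e^{i\theta\cdot x}b_\theta(D+\theta/2),\qquad
|b|_s=\sum_\theta\max_{|\alpha|\le s}\Lambda^{|\alpha|}\sup_\xi|\partial^\alpha b_\theta(\xi)|.
\end{equation}
Then $\|\op(b)\|\le|b|_0$, and $\op(b)$ is self-adjoint if $b$ is \emph{symmetric}, that is,
$b_{-\theta}=\overline{b_\theta}$. We write $b\in\CS(A)$, or $\op(b)\in\CS(A)$, if $|b|_s\ll A$
for every $s$. The symbol of $[\op(b),\op(c)]$ has the coefficients
\[
\sum_{\theta+\phi=\tau}\bigl(b_\theta(\xi+\phi/2)c_\phi(\xi-\theta/2)
-b_\theta(\xi-\phi/2)c_\phi(\xi+\theta/2)\bigr).
\]
Since $|\theta|,|\phi|\le r$, the mean value theorem gives
\begin{equation}\label{gain:eq}
b\in\CS(A),\ c\in\CS(A')\quad\Longrightarrow\quad
[\op(b),\op(c)]\in\CS(AA'r\Lambda^{-1}).
\end{equation}

We call $b$ \emph{resonant} if $\supp b_\theta\subset\{|\xi\cdot\theta|<\Lambda|\theta|\}$ for all
$\theta\ne0$. Given a symmetric symbol $c\in\CS(A)$, put $c^{\mathcal R}_0=c_0$, $\psi_0=0$, and
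\[
c^{\mathcal R}_\theta=\iota\Bigl(\frac{\xi\cdot\theta}{\Lambda|\theta|}\Bigr)c_\theta,\qquad
\psi_\theta=\frac{i(c_\theta-c^{\mathcal R}_\theta)}{2\xi\cdot\theta},\qquad\theta\ne0.
\]
Both symbols are symmetric, and $c^{\mathcal R}\in\CS(A)$ is resonant. The symbol of
$i[H_0,\op(\psi)]$ is $2i(\xi\cdot\theta)\psi_\theta$, and $|\theta|\ge r^{-1}$ for $\theta\ne0$ by
\eqref{II:eq}. Therefore
\begin{equation}\label{hom:eq}
i[H_0,\op(\psi)]=\op(c^{\mathcal R}-c),\qquad\psi\in\CS(Ar\Lambda^{-1}).
\end{equation}

\subsection{Reduction to a resonant operator}
Let $H'=H_0+\op(b)$, where
\[
b_\theta(\xi)=\iota\Bigl(\frac{|\xi|}{6\rho}\Bigr)
\bigl(-2\xi\cdot\tilde a_\theta+(|\tilde a|^2+\tilde V)_\theta\bigr)
\]
and the subscript denotes a Fourier coefficient. Then $b\in\CS(\rho r)$ is symmetric. The
operator $H'$ coincides with $H(\tilde a,\tilde V)$ on the range of $\CP(B(0,2\rho))$, and it
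commutes with $\CP(B(0,7\rho))$.

\begin{thm}\label{gauge:thm}
There are a unitary operator $U$ and a symmetric resonant symbol $z$ such that
\[
\|U^*H'U-H_0-\op(z)\|\ll\rho^{2-J/4}.
\]
Moreover, $\CP(Y)U^{\pm1}\CP(X)$ is negligible if $\dist(X,Y)\ge\rho^{4/5}$.
\end{thm}

\begin{proof}
Put $\sigma=\rho r^3\Lambda^{-2}\le\rho^{-1/4}$. We show by induction on $j=0,\dots,J$ that $H'$
is unitarily equivalent to
\[
H_0+\op(z^{(j)})+\op(c^{(j)})+E_j,
\]
where $z^{(j)}\in\CS(\rho r)$ is resonant, $c^{(j)}\in\CS(\rho r\sigma^j)$, both are symmetric, and
$\|E_j\|\ll\rho r\sigma^J$. For $j=0$ take $z^{(0)}=0$, $c^{(0)}=b$, $E_0=0$.

For the inductive step let $\Psi_j=\op(\psi)$ be given by \eqref{hom:eq} with $c=c^{(j)}$, and write
$\ad Q=i[Q,\Psi_j]$. As $\psi\in\CS(\rho r^2\sigma^j\Lambda^{-1})$, by \eqref{gain:eq} the operation
$\ad$ takes $\CS(A)$ into $\CS(A\sigma^{j+1})$. Let $Q=H_0+\op(z^{(j)}+c^{(j)})$. All symbols have
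compact supports, so no question of domains arises, and Taylor's formula gives
\[
\Bigl\|e^{-i\Psi_j}Qe^{i\Psi_j}-\sum_{n=0}^J\frac{\ad^nQ}{n!}\Bigr\|\le\|\ad^{J+1}Q\|
\ll\rho r\sigma^J.
\]
By \eqref{hom:eq} the sum equals
\[
H_0+\op\bigl(z^{(j)}+(c^{(j)})^{\mathcal R}\bigr)
+\sum_{n=1}^J\frac{\ad^n\op(z^{(j)}+c^{(j)})}{n!}
+\sum_{n=2}^J\frac{\ad^{n-1}\op((c^{(j)})^{\mathcal R}-c^{(j)})}{n!}.
\]
The last two sums belong to $\CS(\rho r\sigma^{j+1})$, which completes the induction. The first
assertion follows with $U=e^{i\Psi_0}\cdots e^{i\Psi_{J-1}}$ and $z=z^{(J)}$.

Next, $\|\Psi_j\|\ll\rho^{1/3}$. Hence $e^{\pm i\Psi_j}$ differs negligibly from its Taylor
polynomial of degree $[\rho^{1/2}]$. That polynomial shifts momenta by at most $r\rho^{1/2}$, and
$Jr\rho^{1/2}<\rho^{4/5}$ for large $\rho$.
\end{proof}

\section{Geometry of resonant chains. Invariant subspaces}\label{geom:sect}

A step from $\xi$ to $\xi+\theta$ is called \emph{resonant} if
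\[
\theta\in\Theta_K\setminus\{0\},\qquad|(\xi+\theta/2)\cdot\theta|<\Lambda|\theta|.
\]
The reverse of a resonant step is resonant, and both endpoints $\eta$ of such a step satisfy
\begin{equation}\label{end:eq}
|\eta\cdot\theta|\le2\Lambda|\theta|.
\end{equation}
A \emph{chain} is a finite sequence of consecutive resonant steps. Infinitely many points may be
reachable by chains from a given one. The next lemma, which follows the induction in
\cite[\S5.2]{PS}, shows that they nevertheless stay close to it. We write $\xi_\GV$ for the
orthogonal projection of $\xi$ on a subspace $\GV$.

\begin{lem}\label{chain:lem}
Suppose that the steps of a chain span a subspace $\GV$ of dimension $m\ge1$. Then every
point $\xi$ of the chain satisfies
\[
|\xi_\GV|\le A_m:=2\Lambda(3r^{d+1})^{m-1}.
\]
In particular, for large $\rho$ every chain has diameter at most $\rho^{4/5}$.
\end{lem}

\begin{proof}
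For $m=1$ this is \eqref{end:eq}. Let $m\ge2$. Walking from $\xi$ to one end of the chain and then to
the other, we may assume that the chain starts at $\xi$. Let $\eta\to\eta+\theta$ be the first
step after which the steps made span $\GV$. The preceding steps span a subspace $\GW$ of
dimension $m-1$. By the inductive hypothesis $|\xi_\GW|,|\eta_\GW|\le A_{m-1}$.

Let $\nu\in\GV$ be a unit vector orthogonal to $\GW$, and let
$\theta_1,\dots,\theta_{m-1}\in\Theta_K$ be a basis of $\GW$. By \eqref{I:eq} and \eqref{II:eq},
\[
|\theta\cdot\nu|=\frac{|\theta_1\wedge\dots\wedge\theta_{m-1}\wedge\theta|}
{|\theta_1\wedge\dots\wedge\theta_{m-1}|}\ge r^{-d}.
\]
Now $\eta\cdot\theta=\eta_\GW\cdot\theta+(\eta\cdot\nu)(\theta\cdot\nu)$ and $\xi-\eta\in\GW$. Thus
\eqref{end:eq} gives
\[
|\xi\cdot\nu|=|\eta\cdot\nu|\le r^{d+1}(2\Lambda+A_{m-1})\le2r^{d+1}A_{m-1},
\]
and so $|\xi_\GV|\le A_m$. Finally, differences of points of the chain lie in $\GV$, and
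$2A_d\ll\rho^{3/4+1/100}$.
\end{proof}

\begin{thm}\label{II:thm}
If $(a,V)$ satisfies Condition II, then $H=H(a,V)$ is stable.
\end{thm}

\begin{proof}
Let $X$ be as in \eqref{balls:eq}, and $v=\CP(X)v$, $\|v\|=1$. Let $\hat X$ consist of the ball
$B(\xi_0,\ep\rho+\rho^{4/5})$ and all points joined to it by chains. This set is open, and it is
contained in $B(\xi_0,\ep\rho+2\rho^{4/5})$ by Lemma \ref{chain:lem}. No resonant step leaves or
enters $\hat X$. Hence $\CP(\hat X)$ commutes with the operator $H_0+\op(z)$ of Theorem
\ref{gauge:thm}. By that theorem, $v(t)=e^{-itH'}v$ satisfies
\[
\|\CP(\R^d\setminus B(\xi_0,2\ep\rho))v(t)\|\ll\rho^{N+2-J/4},\qquad|t|\le\rho^N.
\]
The spectrum of $v(t)$ lies in $B(0,7\rho)$. The norm of $H-H'$ is $O(\rho^2)$ on the range of
$\CP(B(0,7\rho))$, and $O(\rho^{1-M})$ on the range of $\CP(B(0,2\rho))$. Consequently,
\[
\|e^{-itH}v-v(t)\|\ll\rho^N\bigl(\rho^{1-M}+\rho^{N+4-J/4}\bigr).
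\]
The choice $M=2N+1$, $J=12N+16$ proves \eqref{stab:eq}.
\end{proof}

\section{Arbitrary frequencies in the plane}\label{plane:sect}

Now let $d=2$, and assume only Condition I. Fix $J,M\in\mathbb N$ and choose
$\Theta,\tilde a,\tilde V$ satisfying \eqref{I:eq} with $K=2J+2$ and $\delta=1/100$. In this section
\[
\tilde H=H(\tilde a,\tilde V),\qquad r=\rho^\delta,\qquad\Lambda=\rho r^{-2},\qquad
\sigma=r^3\Lambda^{-1}\le\rho^{-1/2}.
\]

\subsection{Approximate eigenfunctions}
A unit vector $\om$ is called \emph{non-resonant} if
$|\om\cdot\theta|\ge20r^{-2}|\theta|$ for all $\theta\in\Theta_K$. Each $\theta\ne0$ excludes arcs
of total length $O(r^{-2})$, and $\card\Theta_K\le r$. So for large $\rho$ every arc of a fixed
length contains a non-resonant vector. Fix such a vector $\om$, and let $Z_s$ be the
$s\Lambda$-neighbourhood of the segment $[\rho\om/2,2\rho\om]$. Then
\begin{equation}\label{nr:eq}
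|\xi\cdot\theta|\ge\Lambda|\theta|,\qquad\xi\in Z_6,\quad\theta\in\Theta_K.
\end{equation}

We consider functions $f(x,\xi)=\sum_{\theta\in\Theta_K}f_\theta(\xi)e^{i\theta\cdot x}$ on
$\R^2\times Z_6$. The classes $\CS(A)$ are defined by the norms \eqref{norm:eq}, with the present
$\Lambda$ and with suprema over $Z_6$. A pointwise product of elements of $\CS(A)$ and $\CS(A')$
lies in $\CS(AA')$, and an $x$-derivative multiplies $A$ by $r$. Below $\nabla$, $\dv$ and $\Delta$
act in $x$.

\begin{lem}\label{riesz:lem}
Let a function $f$ and a vector field $h$ be real and belong to $\CS(A)$. Then there are real
trigonometric polynomials $S$ and $m$, with no frequencies other than those of $f$ and $h$
respectively, such that
\[
\xi\cdot\nabla S=f-f_0,\qquad\xi\cdot\nabla m=\dv h,\qquad\nabla S,\ m\in\CS(A\Lambda^{-1}).
\]
\end{lem}

\begin{proof}
For $\theta\ne0$ put $S_\theta=-if_\theta/(\xi\cdot\theta)$ and
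$m_\theta=\theta\cdot h_\theta/(\xi\cdot\theta)$, and let the mean values be zero. The coefficients of
$\nabla S$ and $m$ are obtained from those of $f$ and $h$ by means of the factor
$\theta/(\xi\cdot\theta)$. By \eqref{nr:eq} its derivatives of order $k\ge0$ are $O(\Lambda^{-1-k})$.
\end{proof}

We have no bound for $S$ itself, because $|\theta|$ may be arbitrarily small. Such a bound will
not be needed, since $S$ will only be used as a real phase.

\begin{lem}\label{wave:lem}
There are real trigonometric polynomials $S(x,\xi)$, $\beta(x,\xi)$ and a real function $E(\xi)$
such that $\varphi=\exp(i\xi\cdot x+iS+\beta)$ satisfies
\[
\tilde H\varphi=(E+q)\varphi,\qquad\nabla S\in\CS(r^3),\quad\beta\in\CS(\sigma),\quad
q\in\CS(r^6\sigma^J).
\]
\end{lem}

\begin{proof}
With $p=\nabla S-\tilde a$ we have
\[
\varphi^{-1}\tilde H\varphi=|\xi|^2
+\bigl\{2\xi\cdot p+|p|^2+\tilde V-|\nabla\beta|^2-\Delta\beta\bigr\}
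-i\bigl\{2(\xi+p)\cdot\nabla\beta+\dv p\bigr\}.
\]
In both braces replace the explicit factor $\xi$ by $\xi/s$, where $s$ is a formal parameter, and
substitute
\[
S=\sum_{j\ge0}s^jS^{(j)},\qquad\beta=\sum_{j\ge1}s^j\beta^{(j)},\qquad
m:=e^{2\beta}=1+\sum_{j\ge1}s^jm^{(j)}.
\]
The second brace, multiplied by $m$, equals $s^{-1}\xi\cdot\nabla m+\dv(mp)$. Let $[\,\cdot\,]_j$
denote the coefficient of $s^j$. Up to order $s^{J-1}$ inclusive, the first brace is independent
of $x$ and the second vanishes, provided that
\begin{align*}
\xi\cdot\nabla S^{(0)}&=\xi\cdot\tilde a+\mathrm{const},\\
2\xi\cdot\nabla S^{(j+1)}&=-\bigl[|p|^2+\tilde V-|\nabla\beta|^2-\Delta\beta\bigr]_j+\mathrm{const},\\
\xi\cdot\nabla m^{(j+1)}&=-\dv\,[mp]_j,\qquad0\le j<J,
\end{align*}
with real constants depending on $\xi$. Here $\beta^{(j)}=\frac12[\log m]_j$ is a linear
combination of products $m^{(j_1)}\cdots m^{(j_k)}$ with $j_1+\dots+j_k=j$.

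We solve these equations successively by Lemma \ref{riesz:lem}. We claim that $[p]_j$ belongs to
$\CS(r^3\sigma^j)$ and has frequencies in $\Theta_{j+1}$, while $m^{(j)}$ and $\beta^{(j)}$ belong to
$\CS(\sigma^j)$ and have frequencies in $\Theta_j$. For $j=0$ this follows from
$\xi\cdot\tilde a\in\CS(\rho r)$ and $\rho r\Lambda^{-1}=r^3$. If the claim holds up to $j$, then the
bracket in the second equation lies in $\CS(r^6\sigma^j)$, with frequencies in $\Theta_{j+2}$, and
$[mp]_j$ lies in $\CS(r^3\sigma^j)$, with frequencies in $\Theta_{j+1}$. Lemma \ref{riesz:lem} gives
the claim for $j+1$.

Now truncate the series for $S$ and $\beta$ after $s^J$, and put $s=1$. The terms of the braces of
order less than $J$, together with $|\xi|^2$, add up to a real function $E(\xi)$. The remaining
terms do not contain the explicit factor $\xi$, and they belong to $\CS(r^6\sigma^J)$.
\end{proof}

\subsection{Barriers}

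\begin{lem}\label{bar:lem}
There is a bounded operator $G$ such that $\|[\tilde H,G]\|\ll\rho^{1-J/2}$, the operator
$G\CP(\R^2\setminus Z_6)$ is negligible, and
\[
\|\CP(Z_1)v\|\ll\|Gv\|+\negl\|v\|,\qquad v\in L^2(\R^2).
\]
\end{lem}

\begin{proof}
Take a real $\chi\in C_0^\infty(Z_4)$ with $\chi=1$ on $Z_3$ and
$|\partial^\alpha\chi|\ll\Lambda^{-|\alpha|}$. Let $G$ have the kernel
\[
(2\pi)^{-2}\int\chi(\xi)\varphi(x,\xi)\overline{\varphi(y,\xi)}\,d\xi.
\]
By Lemma \ref{wave:lem}, the kernel of $[\tilde H,G]$ is given by the same integral with the extra
factor $q(x,\xi)-\overline{q(y,\xi)}$. We use Kuranishi's change of variables. The phase in both
integrals is $\eta\cdot(x-y)$, where
\[
\eta=\xi+\int_0^1\nabla S(y+\tau(x-y),\xi)\,d\tau.
\]
Multiply the last integral by a cut-off in $\xi$, on the scale $\Lambda$, which equals $1$ on $Z_5$ and
is supported in $Z_6$. This does not affect the kernels.

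In the variables $rx$, $ry$, $\xi/\Lambda$, $\eta/\Lambda$, an element of $\CS(A)$ is $O(A)$ with all
derivatives. In these variables, therefore, $\xi\mapsto\eta$ is a diffeomorphism of $\R^2$ which
differs from the identity by $O(\sigma)$ with all derivatives, including those in $x$ and $y$.
Taking $\eta$ as the variable of integration, we see that after the dilation $x\mapsto rx$ the
operator $G$ is a semiclassical pseudo-differential operator with parameter
$r/\Lambda\le\rho^{-1/2}$ and with the amplitude
\[
\chi(\xi)\,e^{\beta(x,\xi)+\beta(y,\xi)}\,|\det\partial\xi/\partial\eta|.
\]
This amplitude is uniformly bounded with all derivatives in the scaled variables. It vanishes for
$\eta\notin Z_5$ and equals $1+O(\sigma)$ for $\eta\in Z_2$. The amplitude of $[\tilde H,G]$ is
$O(r^6\sigma^J)$ with all derivatives.

The boundaries of consecutive sets $Z_s$ are at distance $1$ in the scaled variables. So the three
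assertions follow, respectively, from the Calder\'on--Vaillancourt theorem, the theorem on
products of operators with disjoint supports, and the elliptic parametrix construction, all in the
class of symbols bounded with all derivatives; see \cite[Chapters 7, 8]{DS}.
\end{proof}

\begin{thm}\label{I:thm}
If $d=2$ and $(a,V)$ satisfies Condition I, then $H=H(a,V)$ is stable.
\end{thm}

\begin{proof}
Fix $N$, and take $M=3N+3$, $J=6N+6$. Let $X,Y$ be as in \eqref{balls:eq}, $v=\CP(X)v$, $\|v\|=1$,
and $v(t)=e^{-it\tilde H}v$ for $|t|\le\rho^N$. Since $\|e^{-itH}v\|_{\mathsf H^1}\ll\rho$,
Duhamel's formula and \eqref{I:eq} give
\begin{equation}\label{app:eq}
\|e^{-itH}v-v(t)\|\ll\rho^{-2N-2}.
\end{equation}

Choose non-resonant vectors $\om^\pm$ on the two sides of $\xi_0$, at angles between $4\ep$ and
$5\ep$ from it. Let $Z_s^\pm$ and $G^\pm$ be the corresponding sets and operators. For large $\rho$
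the ball $X$ does not meet $Z_6^\pm$, so $G^\pm v$ is negligible. By Lemma \ref{bar:lem},
\begin{equation}\label{avoid:eq}
\|\CP(Z_1^\pm)v(t)\|\ll\|G^\pm v\|+|t|\,\|[\tilde H,G^\pm]\|+\negl\ll\rho^{-2N-2}.
\end{equation}

Let $\CD$ be the part of the annulus $||\xi|-\rho|<3\ep\rho$ lying in the acute angle between $\om^-$ and
$\om^+$. Then $X\subset\CD\subset B(\xi_0,10\ep\rho)$. The closed $r$-neighbourhood $\mathcal N$ of
$\partial\CD$ is covered by $Z_1^+$, $Z_1^-$ and $\{||\xi|-\rho|\ge2\ep\rho\}$. Hence \eqref{energy:eq},
\eqref{app:eq} and \eqref{avoid:eq} imply that $\|\CP(\mathcal N)v(t)\|\ll\rho^{-2N-2}$.

The operator $\tilde H$ shifts momenta by at most $r$. Therefore
\[
[\tilde H,\CP(\CD)]=[\tilde H,\CP(\CD)]\CP(\mathcal N),\qquad\|[\tilde H,\CP(\CD)]\|\ll\rho^2.
\]
One more application of Duhamel's formula yields $\|(I-\CP(\CD))v(t)\|\ll\rho^{-N}$. Together with
\eqref{app:eq} this is \eqref{stab:eq}.
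\end{proof}

\section{Proof of the Main Theorem}\label{proof:sect}

Under the assumptions of Theorem \ref{main:thm} the operator $H(a,V+W)$ is stable, by Theorems
\ref{II:thm}, \ref{I:thm} and Proposition \ref{imp:prop}. It remains to prove the following
statement, in which almost periodicity plays no role.

\begin{thm}\label{crit:thm}
The expansion \eqref{main:eq} holds for every stable operator $H$ of the form \eqref{h:eq} with
real $a,V\in\Cb$.
\end{thm}

Throughout the section $|x-y|\le L$ and $T=2L+8$. We fix $f\in C_0^\infty(1/2,3/2)$ with
$0\le f\le1$ and $f=1$ near $1$.

\subsection{Absence of returns}
Let $k(t;x,y)$ be the kernel of $f(H/\la)e^{-itH}$.

\begin{lem}\label{ret:lem}
We have $|k(t;x,y)|\ll\rho^d$ for all $t$. If $H$ is stable, then for every $N$
\[
k(t;x,y)=\negl,\qquad T\rho^{-1}\le|t|\le\rho^N.
\]
\end{lem}

\begin{proof}
Since $k(-t;x,y)=\overline{k(t;y,x)}$, we may assume that $t\ge0$. Choose finitely many smooth
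functions $\chi_n$ whose sum is $1$ on the annulus $2/3\le|\xi|\le4/3$, each supported in a ball
$B(\zeta_n,1/20)$ centred in this annulus. By Proposition \ref{calc:prop}(ii),
\[
k(t;x,y)=\sum_n\bigl(f(H/\la)v_n(t)\bigr)(x)+\negl,\qquad
v_n(t)=e^{-itH}\chi_n(D/\rho)\delta_y.
\]
Here $\|v_n(t)\|\ll\rho^{d/2}$, so Proposition \ref{calc:prop}(i) gives the first bound. It also reduces
the second one to showing that each $v=v_n$ is negligible in $L^2(B(x,1))$.

Put $\om=\zeta_n/|\zeta_n|$. The spectrum of $v(0)$ lies in $\{\xi\cdot\om\ge3\rho/5\}$. By stability,
$v(t)$ satisfies the assumptions of Lemma \ref{flux:lem}(ii) for $0\le t\le\rho^N$. Take a real
$w\in C_0^\infty(-1,1)$ with $\int w^2=1$, and let $g(s)=\int_s^\infty w^2$. We regard $w$ and $g$ as
functions of $(t,x')$ by putting $s=(x'-y)\cdot\om-\rho t/2+2$. By \eqref{comm:eq} and Lemma
\ref{flux:lem}(ii),
\[
\frac d{dt}(gv,v)=-2(\Pi wv,wv)+\frac\rho2\|wv\|^2\le\negl.
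\]
At $t=0$ the function $g$ vanishes on $B(y,1)$, and $v(0)$ is negligible outside this ball. So $(gv,v)$
is negligible for all $0\le t\le\rho^N$. Finally, $g=1$ on the half-space
$(x'-y)\cdot\om\le\rho t/2-3$, which contains $B(x,1)$ when $t\ge T/\rho$.
\end{proof}

\subsection{Smooth functions of the operator}
The next lemma is a form of Hadamard's construction; compare \cite[\S17.4]{Hor}. It does not
use stability.

\begin{lem}\label{had:lem}
Let $F\in C_0^\infty(-2\la,2\la)$ satisfy $|F^{(n)}|\ll\rho^{-n}$ for all $n$. Then for $J\ge2d$
\[
F(H)(x,y)=\sum_{j=0}^J(-1)^ju_j(x,y)\,F^{(j)}(H_0)(x,y)+O(\rho^{3d-J}).
\]
\end{lem}

\begin{proof}
Fix $y$. For non-real $z$ let $R_j=j!\,(H_0-z)^{-j-1}\delta_y$. These functions are radial about $y$
and decay exponentially. For $j\ge1$ they satisfy
\[
(H_0-z)R_j=jR_{j-1},\qquad2\nabla R_j=-(x-y)R_{j-1}.
\]
By \eqref{had:eq}, $\bigl(j+(x-y)\cdot(\nabla-ia)\bigr)u_j=-Hu_{j-1}$, where $u_{-1}=0$, and
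$u_0(y,y)=1$. It follows that $(H-z)\sum_{j=0}^Ju_jR_j=\delta_y+(Hu_J)R_J$, that is,
\begin{equation}\label{res:eq}
(H-z)^{-1}\delta_y=\sum_{j=0}^Ju_jR_j-(H-z)^{-1}\bigl((Hu_J)R_J\bigr).
\end{equation}

Let $|\operatorname{Re}z|\le2\la$ and $\tau=|\operatorname{Im}z|/\rho\le1$. The derivative
$\partial_\xi^\alpha(|\xi|^2-z)^{-J-1}$ is $O(\rho^{-J-1}\tau^{-J-1-|\alpha|})$ for $|\xi|\le3\rho$, and
$O(|\xi|^{-2J-2})$ otherwise. The derivatives of $Hu_J$ grow polynomially in $|x-y|$. So Plancherel's
theorem gives, with some $c=c(J,d)$,
\[
\|(Hu_J)R_J\|_{\mathsf H^{2d}}\ll\rho^{3d-J-1}\tau^{-c}.
\]
The norm of $(H-z)^{-1}$ in $\mathsf H^{2d}$, the domain of the $d$-th power of $H$, is
$O((\rho\tau)^{-1})$. By Sobolev's embedding the last term of \eqref{res:eq} is uniformly
$O(\rho^{3d-J-2}\tau^{-c-1})$.

For an integer $n>c+J+1$ put
$\tilde F(\mu+i\eta)=\iota(\eta/\rho)\sum_{j\le n}F^{(j)}(\mu)(i\eta)^j/j!$. Then
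$|\bar\partial\tilde F|\ll\rho^{-1}\tau^n$, and the support of $\tilde F$ has area $O(\rho^3)$. Insert
\eqref{res:eq} into the Helffer--Sj\"ostrand formula \cite[Chapter 8]{DS},
\[
F(H)=\frac1\pi\iint\bar\partial\tilde F(z)(H-z)^{-1}\,d\mu\,d\eta.
\]
The term $R_j$ produces $(-1)^jF^{(j)}(H_0)\delta_y$, and the last term contributes $O(\rho^{3d-J})$.
\end{proof}

\subsection{The Tauberian argument}

\begin{proof}[Proof of Theorem \ref{crit:thm}]
Let $\gamma(t)=\iota(t/(2T))$, and define $\Gamma$ by
\[
\Gamma'(s)=\frac1{2\pi}\int e^{its}\gamma(t)\,dt,\qquad\Gamma(-\infty)=0.
\]
Then $\Gamma$ differs from the Heaviside function by a rapidly decaying function. For $\mu\ge-\la$
define $F$ by
\begin{equation}\label{F:eq}
\mathbf 1_{\mu\le\la}-F(\mu)=f(\mu/\la)\Bigl(\mathbf 1_{\mu\le\la}
-\Gamma\Bigl(\frac{\la-\mu}\rho\Bigr)\Bigr),
\end{equation}
and for $\mu<-\la$ put $F(\mu)=\iota(\mu/(2\la))$. Since $f=1$ near $1$, the function $F$ is smooth and
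satisfies the assumptions of Lemma \ref{had:lem}. For large $\la$ formula \eqref{F:eq} holds on the
whole spectrum of $H$.

\emph{Step I: $e(\la;x,y)-F(H)(x,y)$ is negligible.} Consider the complex measure
$d\nu_{xy}(\mu)=f(\mu/\la)\,d_\mu e(\mu;x,y)$, whose Fourier transform is $k(t;x,y)$, and put
\[
A(h)=\int\Gamma\Bigl(\frac{\la-\mu}h\Bigr)d\nu_{xy}(\mu).
\]
By \eqref{F:eq} the difference in question equals $\nu_{xy}((-\infty,\la])-A(\rho)$. Let
$h=\rho^{-N}$. Then
\[
A(h)-A(\rho)=\frac1{2\pi}\int e^{it\la}\,\frac{\gamma(ht)-\gamma(\rho t)}{it}\,k(t;x,y)\,dt.
\]
The integrand is supported in $T/\rho\le|t|\le2T/h$, so this is negligible by Lemma \ref{ret:lem}.

The measure $\nu_{xx}$ is positive. Majorizing the indicator of an interval $I$ of length $h$ by a
multiple of a Fej\'er kernel, and using Lemma \ref{ret:lem} again, we get
\[
\nu_{xx}(I)\ll h\int_{|t|\le1/h}|k(t;x,x)|\,dt\ll h\rho^d.
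\]
By the Cauchy--Schwarz inequality $|\nu_{xy}|(I)\le(\nu_{xx}(I)\nu_{yy}(I))^{1/2}\ll h\rho^d$. Summation
over intervals of length $h$ now gives
\[
|\nu_{xy}((-\infty,\la])-A(h)|\ll\rho^{d-N}.
\]
As $N$ is arbitrary, Step I is complete.

\emph{Step II: $\partial_\la^je_0(\la;x-y)-(-1)^jF^{(j)}(H_0)(x,y)$ is negligible.} By \eqref{F:eq} and
integration by parts, this difference equals
\begin{equation}\label{free:eq}
\int\Bigl(\mathbf 1_{\mu\le\la}-\Gamma\Bigl(\frac{\la-\mu}\rho\Bigr)\Bigr)g_j(\mu)\,d\mu
=\frac1{2\pi}\int e^{it\la}\,\frac{1-\gamma(\rho t)}{it}\,\hat g_j(t)\,dt,
\end{equation}
where $g_j(\mu)=f(\mu/\la)\partial_\mu^{j+1}e_0(\mu;x-y)$ and
$\hat g_j(t)=\int e^{-it\mu}g_j(\mu)\,d\mu$. We have
\[
\partial_\mu e_0(\mu;x-y)=\frac{\mu^{d/2-1}}{2(2\pi)^d}
\int_{\mathbb S^{d-1}}e^{i\sqrt\mu\,\om\cdot(x-y)}d\om.
\]
Thus $\hat g_j$ is an average of oscillatory integrals with the phases $\sqrt\mu\,\om\cdot(x-y)-t\mu$
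and with amplitudes that vary on the scale $\la$. For $|t|\ge T/\rho$ and $\mu\ge\la/2$ the
$\mu$-derivative of the phase is at least $|t|-L/\rho\ge|t|/2$ in modulus. Repeated integration by
parts gives $|\hat g_j(t)|\ll\rho^d(\la|t|)^{-n}$ for these $t$ and every $n$. Hence \eqref{free:eq} is
negligible.

Steps I and II, together with Lemma \ref{had:lem}, show that for every $J'\ge2d$
\[
e(\la;x,y)=\sum_{j=0}^{J'}u_j(x,y)\,\partial_\la^je_0(\la;x-y)+O(\rho^{3d-J'}).
\]
The $j$-th term is $O(\rho^{d-j})$, so the choice $J'=J+2d$ gives \eqref{main:eq}. This proves Theorem
\ref{crit:thm}, and with it Theorem \ref{main:thm}.
\end{proof}

\end{document}
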